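\documentclass{amsart}
\usepackage{amssymb}
\title{Pluriclosed flow on nilmanifolds and on Hopf surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\db}{\bar\partial}

\begin{document}
\begin{abstract}
We prove the existence conjecture of Streets and Tian for the pluriclosed flow, with arbitrary initial metric, on all nilmanifolds, all Hopf surfaces and all Inoue surfaces. On a diagonal Hopf surface we show that the flow converges, modulo automorphisms, to the steady soliton, as predicted by Streets. The proofs compare the evolving connection with skew-symmetric torsion to flat connections which need not preserve any metric. For 2-step nilpotent Lie groups these connections are read off from the Lie bracket.
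\end{abstract}
\maketitle

\section{Introduction}

A hermitian metric $g$ with fundamental form $\omega$ determines a hermitian connection whose torsion is a three form, the Bismut connection \cite{Bi}. The metric is called pluriclosed, or strong KT, when this form is closed, that is, when $\partial\db\omega=0$. Every compact complex surface carries such metrics. The pluriclosed flow of Streets and Tian \cite{ST1,ST2} is the equation
\[
\partial_t\omega=-\rho^{1,1},
\]
where $\rho$ is the Ricci form of the Bismut connection. It preserves the pluriclosed condition and extends the K\"ahler--Ricci flow.

Streets and Tian conjectured in \cite{ST2} that on a compact manifold the flow exists as long as the Aeppli class $[\omega_0]-tc_1$ contains a pluriclosed metric. For the manifolds considered here this means existence for all time. In his programme for the geometrization of complex surfaces \cite{St3}, Streets predicts moreover that on a Hopf surface of class 1 the flow converges to a steady soliton.

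Invariant solutions on locally homogeneous surfaces and on nilmanifolds were studied in \cite{Bo,EFV2,AL}. For arbitrary initial metrics, Garcia-Fernandez, Jordan and Streets \cite{GJS} proved long time existence on minimal non-K\"ahler surfaces of nonnegative Kodaira dimension. They also proved convergence in the class of a Bismut flat metric, which covers the standard Hopf surfaces. Streets and Wang \cite{SW} proved long time existence on Oeljeklaus--Toma manifolds, among which are the Inoue surfaces $S_M$. The solitons on Hopf surfaces were constructed in \cite{St2} and made explicit by Streets and Ustinovskiy \cite{SU}, who showed that they attract the generalized K\"ahler metrics of maximal symmetry; see also \cite{ZZ}. As far as we know, long time existence for arbitrary data was open on general Hopf surfaces, on the Inoue surfaces $S^\pm$ and on general nilmanifolds.

We prove that the flow exists for all time, for every initial pluriclosed metric, on every nilmanifold with an invariant complex structure (Theorem 3.1) and on every Hopf or Inoue surface (Theorem 4.1). With \cite{GJS}, this settles the existence conjecture for all minimal non-K\"ahler surfaces except those of class VII with $b_2>0$.

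Our main result concerns the surface $(\C^2\setminus0)/\langle\gamma\rangle$, where $\gamma={\rm diag}(\alpha_1,\alpha_2)$ is a contraction. Put $a=-\log|\alpha_1|$ and $b=-\log|\alpha_2|$, and define $r>0$ by $r^{-2a}|z_1|^2+r^{-2b}|z_2|^2=1$, as in \cite{GO}. We show that every solution converges smoothly, after pull back by automorphisms, to a multiple of
\begin{equation}\label{sol}
g_{a,b}=\frac{b\,r^{-2a}|dz_1|^2+a\,r^{-2b}|dz_2|^2}{a\,r^{-2a}|z_1|^2+b\,r^{-2b}|z_2|^2}
\end{equation}
(Theorem 5.1; the case $\alpha_1=\alpha_2$ is in \cite{GJS}). No symmetry of the initial metric is assumed.

There is a resemblance to the work of Dotti and Fino \cite{DF} on HKT structures on 2-step nilpotent Lie groups. They encode the geometry with torsion in constant matrices, the map $j$ dual to the bracket. Their structures carry, besides the Bismut connection, a flat connection which does not preserve the metric, and the central 1-forms are Bismut parallel. The matrices can be varied continuously without losing these properties. Similar features appear here in the strong KT setting.

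In Section 2 we show that a flat connection of this kind controls the flow. The estimate is the Calabi type identity of \cite{JS,GJS}, applied there with a metric background connection; we observe that the background may have arbitrary holonomy, and may even move in an affine family. In Section 3 the flat connections are built from the bracket of a nilpotent Lie algebra. In Section 4 we deform the holonomy of the flat structure of the standard Hopf surface. In the last section we prove convergence, and identify the limit by means of two parallel sections.

\section{Pluriclosed structures and flat connections}

Let $M$ be a compact connected complex manifold with a pluriclosed metric $g$, and let
$T_{jk\bar l}=\partial_jg_{k\bar l}-\partial_kg_{j\bar l}$
be its Chern torsion. In a unitary frame the flow reads \cite{ST1}
\begin{equation}\label{flow}
\partial_tg_{j\bar k}=-S^g_{j\bar k}+Q_{j\bar k},\qquad
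Q_{j\bar k}=\sum_{p,r}T_{jp\bar r}\overline{T_{kp\bar r}}.
\end{equation}
Here and below $S$ is the trace $g^{p\bar q}F_{p\bar q}$ of the Chern curvature of a hermitian bundle. A unique solution exists for a short time. We write $\Delta=g^{p\bar q}\partial_p\partial_{\bar q}$ and $\Box=\partial_t-\Delta$, and call a function $f$ caloric if $\Box f=0$.

Since $g$ is pluriclosed, there are local $(2,0)$-forms $\beta$ with $T_{jk\bar l}=\partial_{\bar l}\beta_{jk}$; we write $T=\db\beta$. Two such potentials differ by a holomorphic 2-form $B$. Gluing copies of $T^{1,0}\oplus\Lambda^{1,0}$ by the maps $X+\xi\mapsto X+\xi+\iota_XB$ gives a holomorphic extension
\[
0\to\Lambda^{1,0}\to\cQ\stackrel{\pi}{\to}T^{1,0}\to0,
\]
with the quadratic form $q(X+\xi)=\xi(X)$ and the hermitian metric
\begin{equation}\label{G}
|X+\xi|_G^2=|X|_g^2+|\xi-\iota_X\beta|_g^2 .
\end{equation}
Up to isomorphism, $(\cQ,\pi,q)$ is determined by the class $[T]\in H^1(M,\Omega^2)$. The metric $g$ is the quotient of $G$ by $\pi$. The Chern connection $\nabla$ of $G$ corresponds to the metric connection on $M$ whose torsion is opposite to that of the Bismut connection \cite{Bi,GJS}.

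We use the following result of \cite{St1,GJS}. Along the flow the potentials can be taken of the form $\beta+b_t$, with $b_t$ a global $(2,0)$-form, so that $\cQ$ does not change, and $G^{-1}\partial_tG=-S^G$. In a holomorphic frame this is
\begin{equation}\label{HE}
\Box G=-g^{p\bar q}\,\partial_{\bar q}G\;G^{-1}\partial_pG .
\end{equation}
In the formulas below, norms are taken with $g$ and $G$, and $\nabla$ applied to a tensor denotes the $(1,0)$-part of the Chern connections. The letter $C$ denotes constants independent of time.

\begin{lemm}
i) If $s$ is a local holomorphic section of $\cQ$, then $\Box|s|^2=-|\nabla s|^2$, and $\Box\log|s|^2\le0$ where $s\neq0$.

ii) Let $\Xi$ be one of the following: $\partial c$, with $c$ caloric; the difference between the Chern connection of $G$ and a fixed local holomorphic connection on $\cQ$; a holomorphic section of $\Lambda^{1,0}\otimes{\rm End}\,\cQ$. Then $\Box|\Xi|^2\le-|\nabla\Xi|^2$.
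\end{lemm}

\noindent{\bf Proof.} In i), $\partial_t|s|^2=-\langle Ss,s\rangle$ and $\Delta|s|^2=|\nabla s|^2-\langle Ss,s\rangle$. The second assertion follows by Cauchy--Schwarz.

For ii) we follow the computation in \cite{JS,GJS}. In each case $\Xi$ is a $(1,0)$-form with values in a bundle $E$, which is trivial or ${\rm End}\,\cQ$. The form $\db\Xi$ is closed for the covariant exterior derivative; in the second case it is, up to sign, the curvature of $G$. Also $\partial_t\Xi_k=\nabla_k(g^{p\bar q}\nabla_{\bar q}\Xi_p)$. Hence, in a unitary frame,
\[
\partial_t\Xi_k=\nabla_p\nabla_{\bar p}\Xi_k-T_{kp\bar r}\nabla_{\bar p}\Xi_r .
\]
By (\ref{flow}), the variation of the metrics contributes $-\langle S\Xi,\Xi\rangle-Q(\Xi,\Xi)$ to $\partial_t|\Xi|^2$, where $S$ is that of $\Lambda^{1,0}\otimes E$. On the other hand
\[
\Delta|\Xi|^2=|\nabla\Xi|^2+|\bar\nabla\Xi|^2+2\,{\rm Re}\langle\nabla_p\nabla_{\bar p}\Xi,\Xi\rangle-\langle S\Xi,\Xi\rangle .
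\]
Subtracting, one obtains
\[
\Box|\Xi|^2=-|\nabla\Xi|^2-\sum_{p,r}\Big|\nabla_{\bar p}\Xi_r+\sum_k\overline{T_{kp\bar r}}\,\Xi_k\Big|^2 .\qquad\qed
\]

Let $\tilde M\to M$ be a Galois covering with group $\Gamma$, and let $\chi:\Gamma\to\R^d$ be a homomorphism, with $d=0$ allowed. By solving a linear parabolic equation on $M$ we obtain a caloric map $c:\tilde M\to\R^d$ with $c\circ\gamma=c+\chi(\gamma)$. Lemma 2.1 gives $|\partial c|\le C$. We call a family $\sigma_k$, $k\in\R^d$, of tensors or connections on $\tilde M$ {\em equivariant} if it is affine in $k$ and $\gamma^*\sigma_k=\sigma_{k-\chi(\gamma)}$.

\begin{lemm}
Let $\sigma_k$ be an equivariant family of holomorphic sections of $\cQ$, or let $\sigma_k=\nabla-\nabla^k$ for an equivariant family of holomorphic connections $\nabla^k$. Then $|\sigma_k|^2\le C(1+t+|k-c|^2)$. If $d=0$, then $|\sigma_0|\le C$.
\end{lemm}

\noindent{\bf Proof.} The case $d=0$ is the maximum principle on $M$. In general $\nu_k=\sigma_k-\sigma_0$ is holomorphic, $\Gamma$-invariant and linear in $k$. So $|\nu_k|^2\le C_0|k|^2$, by Lemma 2.1. The function
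\[
\Psi(x,k,t)=|\sigma_k|^2-C_1(1+|k-c|^2)-C_2t
\]
is invariant under $(x,k)\mapsto(\gamma x,k+\chi(\gamma))$. For large $C_1>C_0$ it is negative at $t=0$, and on compact time intervals it tends to $-\infty$ as $|k-c|\to\infty$. Hence it attains its maximum there. For fixed $k$ we have $\Box\Psi\le2C_1|\partial c|^2-C_2$, which is negative for large $C_2$. Thus $\Psi\le0$. \qed

\medskip

Suppose now that $\nabla^k$ is an equivariant family of {\em flat} holomorphic connections on $\cQ$. A {\em standard chart of size} $\Lambda\ge2$ at $(x,t)$ consists of holomorphic coordinates $y$ centred at $x$, defined on $|y|<1/\Lambda$, and of a $\nabla^k$-parallel frame with $k=c(x,t)$. We require that $\Lambda^{-1}\le G(x,t)\le\Lambda$ in this frame, and that $\pi$ have one of two forms. It is either the projection $\C^n\oplus\C^n\to\C^n$, or the map $A\mapsto A(z_0+y)$ on $2\times2$ matrices, with $z_0\in\C^2$ a unit vector.

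\begin{prop}
Suppose that on each bounded time interval on which the solution exists there is a $\Lambda$ such that every $(x,t)$ has a standard chart of size $\Lambda$. Then the solution exists for all time.

If $d=0$ and $\Lambda$ is independent of the interval, then the curvature and the torsion are uniformly bounded, and $G_s$ and $G_t$ are uniformly equivalent for $|s-t|\le1$.
\end{prop}

\noindent{\bf Proof.} Fix a bounded interval and a standard chart at $(x,t)$. In this proof the constants may depend on both $\Lambda$ and the interval. In the chart $\nabla-\nabla^k=G^{-1}\partial G$, and two-sided bounds for $G$ give two-sided bounds for $g$.

Consider the times $s\in[t,t+1]$ up to which $(2\Lambda)^{-1}\le G(0,\cdot)\le2\Lambda$ and $|c(0,\cdot)-k|\le1$. By Lemma 2.2 and $|\partial c|\le C$, the euclidean gradients of $G$ and $c$ are bounded in terms of $G^{\pm1}$ and $|c-k|$. Integrating along rays, we find $\epsilon>0$ such that at these times $G^{\pm1}$, $c-k$, $dG$ and $dc$ are bounded on $|y|\le\epsilon$.

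By (\ref{HE}), each real component $f$ of $G$ or $c$ then has $\Box f$ bounded, and the coefficients of $\Box$ are uniformly elliptic. For small $\delta>0$ we compare $\pm(f-f(0,t))$ with
\[
C\delta+\frac{C}{\delta}\big(|y|^2+C'(s-t)\big).
\]
This gives $|f(0,s)-f(0,t)|\le C\sqrt{s-t}$. After decreasing $\epsilon$, the bounds therefore hold for all $s\le t+\epsilon$ at which the solution exists. The same barrier, centred at other points, shows that $G$ is H\"older continuous in time.

Interior $W^{2,p}$ and Schauder estimates \cite{Li} for (\ref{HE}) now bound all derivatives of $G$ on $|y|\le\epsilon/2$ for $t+\epsilon/2\le s\le t+\epsilon$. If the maximal time $t_*$ were finite, we could take $\epsilon<t_*$ and $t=t_*-3\epsilon/4$, and cover $M$ by finitely many of these balls. The solution would extend smoothly to $t_*$, hence beyond it, a contradiction.

Under the last hypothesis all the constants are independent of the interval, which gives the remaining assertions. \qed

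\subsection{Examples}

\begin{enumerate}
\item Let $M=D/\Gamma$, where $\Gamma$ acts on the domain $D\subset\C^n$ by complex affine maps. Suppose that the initial torsion has a potential $\beta$ on $D$. Suppose also that there are holomorphic 2-forms $\ell_k$, linear in $k\in\R^d$, such that
\begin{equation}\label{aff}
\gamma^*(\beta-\ell_k)-(\beta-\ell_{k-\chi(\gamma)})\quad\mbox{has constant coefficients}
\end{equation}
for all $\gamma$ and $k$. Each potential $\beta-\ell_k$ identifies $\cQ$ with the trivial bundle $\C^n\oplus(\C^n)^*$, and so defines a flat connection $\nabla^k$. These connections form an equivariant family.

Given $(x,t)$, choose affine coordinates centred at $x$ in which $g(x,t)$ is the identity. Subtract a constant form from the evolving potential, so that it vanishes at $(x,t)$. Then $G(x,t)$ is the identity. We obtain a standard chart as soon as a ball of definite radius in these coordinates lies in $D$, which is automatic if $D=\C^n$.

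\item The Inoue surfaces \cite{In} are affine quotients of $D=\{(w,z):{\rm Im}\,w>0\}$. For $S_M$ the group is generated by translations and by $(w,z)\mapsto(\alpha w,\eta z)$, with $\alpha|\eta|^2=1$. We put $\beta_0=\bar z\,dw\wedge dz$.

For $S^\pm$ the group is generated by maps $(w,z)\mapsto(w+a_j,z+b_jw+c_j)$ with real coefficients, and by $(w,z)\mapsto(\alpha w,\pm z+h)$, where $\alpha>1$ and $h=0$ for $S^-$. We put
\[
\beta_0=\frac{1}{{\rm Im}\,w}\Big({\rm Im}\,z-\frac{{\rm Im}\,h}{\log\alpha}\log{\rm Im}\,w\Big)\,dw\wedge dz .
\]

In all cases $\gamma^*\beta_0-\beta_0$ is constant, so $\db\beta_0$ descends to $M$. Its product with the $\db$-closed form $d\bar w/{\rm Im}\,w$ is a nonzero constant multiple of a volume form. Hence its class is nonzero, and it spans $H^1(M,\Omega^2)$, since $h^{2,1}=h^{0,1}=1$. So the torsion of any pluriclosed metric has as a potential a multiple of $\beta_0$ plus a form on $M$, and (\ref{aff}) holds with $d=0$.

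The function $|dw|^2/({\rm Im}\,w)^2$ is defined on $M$. Its logarithm is a subsolution, by Lemma 2.1 and $\Delta\log{\rm Im}\,w\le0$. Therefore $|dw|\le C\,{\rm Im}\,w$, and a ball of fixed radius lies in $D$. By Proposition 2.1, the flow exists for all time, with bounded curvature.
\end{enumerate}

\section{Pluriclosed flow on nilpotent Lie groups}

Let $N$ be a simply connected nilpotent Lie group with a left invariant complex structure $J$. Let $M=\Gamma\backslash N$ be a compact quotient, and let $g_0$ be a pluriclosed metric on $M$, not necessarily invariant. Its average $\hat g$ is an invariant pluriclosed metric (compare \cite{FG}). By \cite{EFV1,AN}, it follows that the centre $\mathfrak z$ of the Lie algebra $\mathfrak n$ is $J$-invariant and that $[\mathfrak n,\mathfrak n]\subset\mathfrak z$.

As in \cite{DF}, we split $\mathfrak n=\mathfrak v\oplus\mathfrak z$ orthogonally and describe everything through the bracket $\mathfrak v\times\mathfrak v\to\mathfrak z$, or equivalently through the map $j:\mathfrak z\to\mathfrak{so}(\mathfrak v)$. We need two lemmas.

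\begin{lemm}
There are holomorphic coordinates $(z,w)\in\C^m\times\C^l$ on $N$, and bilinear maps $\lambda,\mu$, such that the invariant $(1,0)$-forms dual to $\mathfrak v$ and $\mathfrak z$ are the components of $dz$ and
\[
\theta=dw+\lambda(z,dz)+\mu(\bar z,dz).
\]
The left translations are the complex affine maps
\begin{equation}\label{tr}
(z,w)\mapsto\big(z+z',\;w+w'-\lambda(z',z)-\mu(\bar z',z)\big).
\end{equation}
If $J$ is abelian, one can take $\lambda=0$.
\end{lemm}

\noindent{\bf Proof.} The invariant $(1,0)$-forms $\varphi$ dual to $\mathfrak v$ are closed. Since $J$ is integrable, those dual to $\mathfrak z$ satisfy $d\theta=\lambda(\varphi,\varphi)+\mu(\bar\varphi,\varphi)$, with $\lambda$ skew-symmetric. The structure $J$ is abelian exactly when $\lambda=0$. For these $\lambda$ and $\mu$, the maps (\ref{tr}) form a simply transitive group which preserves $dz$ and $dw+\lambda(z,dz)+\mu(\bar z,dz)$. These forms have the same structure equations, so this group is $(N,J)$. \qed

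\begin{lemm}
The torsion of $g_0$ has a potential on $N$ satisfying (\ref{aff}), where $\chi(\gamma)=z'\in\C^m$ is the first component of the translation. If $J$ is abelian, one can take $d=0$.
\end{lemm}

\noindent{\bf Proof.} The manifold $M$ is a principal holomorphic torus bundle over a complex torus, and its Dolbeault cohomology is computed by invariant forms \cite{CFGU}. Averaging commutes with $\db$. Hence the torsion of $g_0$ differs from the torsion $\hat T$ of $\hat g$ by $\db$ of a $(2,0)$-form on $M$, and it suffices to treat $\hat T$.

Give $z,z'$ weight 1 and $w,w'$ weight 2, with the same weights for conjugates and differentials. The metric $\hat g$ is the sum of constant hermitian forms in $dz$ and in $\theta$. So $\hat T$ is a polynomial form of weight 4. By the Dolbeault lemma for polynomial forms, $\hat T=\db\beta$ with $\beta$ polynomial of weight 4.

For a translation $\gamma$ the form $\gamma^*\beta-\beta$ is holomorphic. It has total weight 4 in all the variables, including $(z',w')$, and it vanishes for $(z',w')=0$. Its nonconstant terms must therefore be of type $z_i\,dz_j\wedge dz_k$, with coefficients $\R$-linear in $z'$. Call their sum $\ell_{z'}$. A translation changes any $\ell_k$ by a constant form, and (\ref{aff}) follows.

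If $\lambda=0$, then $d\bar\theta=\bar\mu(dz,d\bar z)$, and the coefficients of $\hat T$ depend only on $\bar z$. We can then choose $\beta$ with coefficients depending only on $\bar z$, and $\ell=0$. \qed

\begin{teo}
On a compact nilmanifold with an invariant complex structure, the pluriclosed flow exists for all time for every initial pluriclosed metric. If the complex structure is abelian, the curvature is uniformly bounded.
\end{teo}

\noindent{\bf Proof.} By the two lemmas we are in the situation of Example 1, with $D=\C^{m+l}$. Proposition 2.1 applies. \qed

\medskip

\noindent{\bf Remark 1.} For the product of $\R$ and the 3-dimensional Heisenberg group, $\beta$ is a multiple of $\bar z\,dz\wedge dw$, and the flat connection has nontrivial unipotent holonomy. It preserves no hermitian metric, so it cannot serve as a Bismut flat background in the sense of \cite{GJS}.

\section{Deformations of the Hopf structure}

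Every Hopf surface is finitely covered by a primary one, $M=(\C^2\setminus0)/\langle\gamma\rangle$, where \cite{Ko}
\begin{equation}\label{nf}
\gamma(z)=(\alpha_1z_1+\lambda z_2^m,\;\alpha_2z_2),\qquad0<|\alpha_j|<1,\quad\lambda(\alpha_1-\alpha_2^m)=0 .
\end{equation}
We describe $\cQ$ for all these surfaces by one model, in which only the action of $\gamma$ varies.

Let $\cQ_0$ be the trivial bundle over $\C^2\setminus0$ with fibre the $2\times2$ matrices, and let $\pi(A)=Az$. The kernel of $\pi$ is isotropic for the quadratic form $\det$, which identifies it with $\Lambda^{1,0}$. A linear map $P$ lifts to $\cQ_0$ by $A\mapsto PAP^{-1}$. For fixed $m$, the invertible maps $\psi(z)=(\alpha_1z_1+\lambda z_2^m,\alpha_2z_2)$ form a group, which lifts by
\[
A\longmapsto
\begin{pmatrix}\alpha_1&m\lambda z_2^{m-1}\\0&\alpha_2\end{pmatrix}A
\begin{pmatrix}\alpha_1&\lambda z_2^{m-1}\\0&\alpha_2\end{pmatrix}^{-1}.
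\]
The left factor is $d\psi$, and the inverted matrix sends $z$ to $\psi(z)$. So the lifts preserve $\pi$ and $\det$. In particular $\cQ_0$ descends to $M$.

\medskip

\noindent{\bf Claim 1.} For any pluriclosed metric on $M$, the triple $(\cQ,\pi,q)$ is isomorphic to $(\cQ_0,\pi,\kappa\det)$ for some $\kappa\neq0$.

\medskip

Over $z_1\ne0$ the matrices with zero second column give a holomorphic isotropic splitting of $\pi$, and similarly over $z_2\neq0$. Hence $(\cQ_0,\pi,\det)$ has a class in $H^1(M,\Omega^2)$, which is multiplied by $\kappa$ when $\det$ is. This class is nonzero. Indeed, a holomorphic splitting would extend to $\C^2$ by Hartogs' theorem, whereas $Az$ vanishes at the origin.

The class $[T]$ is also nonzero. Otherwise $\omega$ would be the $(1,1)$-part of a symplectic form, while $b_2(M)=0$. Since $h^{2,1}=1$, the claim follows.

\medskip

After a parabolic rescaling of the flow we may assume $|\kappa|=1$. By (\ref{G}), there are $G$-unitary frames in which $q$ has the standard split form. The group $SO(4,\C)$ acts transitively on the hermitian metrics with this property. Hence at each point
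\begin{equation}\label{PQ}
|A|_G=\|PAR^{-1}\|\qquad\mbox{for some }P,R\in SL(2,\C),
\end{equation}
where $\|\cdot\|$ is the Hilbert--Schmidt norm.

\medskip

\noindent{\bf Claim 2.} The hypothesis of Proposition 2.1 holds on $M$. If $\gamma$ is linear, it holds with $d=0$ and a uniform $\Lambda$.

\medskip

Let $\nabla^0$ be the trivial connection and let $I_0$ be the identity matrix. If $\gamma$ is linear, both descend to $M$, and $|I_0|\le C$.

Otherwise we rescale $z_1$ so that $\gamma=\psi_1\circ{\rm diag}(\alpha_2^m,\alpha_2)$, where $\psi_k(z)=(z_1+kz_2^m,z_2)$. The maps $\psi_k$ commute with the diagonal factor, which preserves $\nabla^0$ and $I_0$. Denote the elementary matrices by $E_{jk}$. The lift of $\psi_k$ is $\exp(kz_2^{m-1}\mathsf n)$, where $\mathsf n(A)=mE_{12}A-AE_{12}$. Thus
\[
\nabla^k=\psi_k^*\nabla^0=\nabla^0+k\,d(z_2^{m-1})\otimes\mathsf n,\qquad
I_k=\psi_k^*I_0=I_0-(m-1)kz_2^{m-1}E_{12}.
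\]
These are equivariant families, with $d=1$ and $\chi(\gamma)=-1$. By Lemma 2.2, $|I_k|^2\le C(1+t)$ at $(x,t)$ for $k=c(x,t)$.

Using $\psi_k$ as coordinates, we may assume $k=0$. Then (\ref{PQ}) bounds $\|PR^{-1}\|=\|RP^{-1}\|$. Take the coordinates $z'=Pz/|Px|$ and the frame $A'=PAP^{-1}$. Then $\pi(A')=A'z'$, the point $x$ lies on the unit sphere, and $|A'|_G=\|A'PR^{-1}\|$ at $(x,t)$. This is a standard chart of the required size.

\begin{teo}
On every Hopf surface and every Inoue surface, the pluriclosed flow exists for all time for every initial pluriclosed metric. The curvature is uniformly bounded on Inoue surfaces and on Hopf surfaces finitely covered by a linear one.
\end{teo}

\noindent{\bf Proof.} Existence and curvature bounds can be checked on a finite covering. So the Hopf case follows from Claim 2 and Proposition 2.1. The Inoue case is Example 2. \qed

\medskip

\noindent{\bf Remark 2.} A surface of class VII with $b_2=0$ is a Hopf or an Inoue surface \cite{Te}. Hence Theorem 4.1 and \cite{GJS} give the existence conjecture for all minimal non-K\"ahler surfaces outside class VII with $b_2>0$.

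\section{Geometrical consequences}

From now on $\gamma={\rm diag}(\alpha_1,\alpha_2)$, with $a$ and $b$ as in the introduction, and $|\kappa|=1$. The symbols $O(1)$ and $\approx$ (equivalence up to constant factors) are uniform in time. We first show that the metric is described by a single function, up to bounded factors. We then show that it cannot develop a long neck.

The sections $E_{11}$ and $E_{22}$ descend to $M$. The function $u=\log|E_{21}|^2$ satisfies $u\circ\gamma=u+2(b-a)$. Let $\tilde u$ be the caloric function with the same period and the same initial value.

\begin{lemm}
We have $u=\tilde u+O(1)$ and $|\partial\tilde u|\le C$, and for $A=(A_{jk})$
\begin{equation}\label{shape}
|A|_G^2\approx|A_{11}|^2+|A_{22}|^2+e^{u}|A_{21}|^2+e^{-u}|A_{12}|^2 .
\end{equation}
\end{lemm}

\noindent{\bf Proof.} In (\ref{PQ}), let $p_j$ be the lengths of the columns of $P$, and let $r_k$ be the lengths of the rows of $R^{-1}$. Then $|E_{jk}|=p_jr_k$, $p_1p_2\ge1$ and $r_1r_2\ge1$. By Lemma 2.1, $p_1r_1$ and $p_2r_2$ are bounded. So the four products $p_1r_1$, $p_2r_2$, $p_1p_2$, $r_1r_2$ are all $\approx1$. In particular the columns of $P$ are uniformly transversal, and so are the rows of $R^{-1}$. This gives (\ref{shape}).

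The functions $u-\tilde u$ and $\log|E_{12}|^2+\tilde u$ are subsolutions on $M$, hence bounded above. The second equals $\tilde u-u+O(1)$, so $u-\tilde u$ is bounded. The gradient bound follows from Lemma 2.1. \qed

\medskip

On the complement in $M$ of the two curves $z_1z_2=0$, put $x_j=\log z_j$ and
\[
\sigma=\frac1a\log|z_1|^2-\frac1b\log|z_2|^2,\qquad\tau=\log|z_1/z_2|^2-\tilde u .
\]
Both functions tend to $+\infty$ at $z_2=0$ and to $-\infty$ at $z_1=0$. We include these curves in the sets $\{\sigma\ge{\rm const}\}$ and $\{\sigma\le{\rm const}\}$ respectively. Taking the quotient of (\ref{shape}) by $\pi$ gives
\begin{equation}\label{gshape}
g\approx\frac{e^\tau|dx_1|^2+|dx_2|^2}{1+e^\tau}.
\end{equation}
We shall use the functions
\[
v_+=b\sigma-\tau=\tilde u+\Big(\frac ba-1\Big)\log|z_1|^2,\qquad
v_-=a\sigma-\tau=\tilde u+\Big(1-\frac ab\Big)\log|z_2|^2 .
\]
They are smooth and caloric on the subsets $z_1\ne0$ and $z_2\neq0$ of $M$, respectively.

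The level sets of $\sigma$ are 3-tori of fixed euclidean diameter in the coordinates $x_j$. By (\ref{gshape}) and the gradient bound, $\tau$ oscillates by at most a constant $C_1$ on each of them.

Along a ray $s\mapsto(z_1,e^{-s}z_2)$, the function $\sigma$ increases linearly and $\partial_s\tau=2-\partial_s\tilde u$. Both the speed of the ray and $|\partial_sv_+|=|\partial_s\tilde u|$ are at most $Ce^{-\tau/2}$. Choose $C_0>C_1$ so large that $\partial_s\tau\ge1$ whenever $\tau\ge C_0-C_1$. From a point where this inequality holds, the rest of the ray has bounded length, and $v_+$ varies along it by $O(1)$. We also take $C_0$ large enough for the symmetric statements about the rays $(e^{-s}z_1,z_2)$, the condition $\tau\le-C_0+C_1$ and the function $v_-$.

Define
\[
\sigma_+(t)=\min\{\sigma:\tau\ge C_0\},\qquad\sigma_-(t)=\max\{\sigma:\tau\le-C_0\}.
\]
Then $\sigma_-<\sigma_+$. On the neck $\sigma_-\le\sigma\le\sigma_+$ we have $|\tau|\le C_0$, so $g$ is equivalent there to the euclidean metric in the $x_j$. The two remaining caps have bounded diameter, and
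\begin{equation}\label{v}
\begin{aligned}
v_+&=b\min(\sigma,\sigma_+)+O(1)\quad\mbox{on }\{\sigma\ge\sigma_-\},\\
v_-&=a\max(\sigma,\sigma_-)+O(1)\quad\mbox{on }\{\sigma\le\sigma_+\}.
\end{aligned}
\end{equation}

\begin{lemm}
The length $L=\sigma_+-\sigma_-$ of the neck is bounded.
\end{lemm}

\noindent{\bf Proof.} By Proposition 2.1, $G$ changes by a bounded factor in unit time. So $\tilde u$ and $v_\pm$ change by $O(1)$. By (\ref{v}), evaluated on the two curves, so do $\sigma_\pm$. Set
\[
m_+(t)=\max_{\sigma\ge\sigma_-}v_+,\qquad m_-(t)=\min_{\sigma\le\sigma_+}v_- .
\]
Then $m_+/b-m_-/a=L+O(1)$. It suffices to show that this quantity does not increase from $t_0$ to $t_0+1$ when $L(t_0)$ is large.

Let $\sigma_0$ be the midpoint of the neck at time $t_0$. Put $D=\{\sigma\ge\sigma_0\}$ and $f=m_+(t_0)-v_+$. By (\ref{v}) there is a constant $C_2$ such that, for $t_0\le t\le t_0+1$,
\[
f\ge1\quad\mbox{on }\ \sigma_0\le\sigma\le\sigma_+(t_0)-C_2 .
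\]
If $L(t_0)$ is large, this region contains $\partial D$, and the maximum $m_+(t)$ is attained in $D$. Since $f$ is caloric on $D$ and nonnegative at time $t_0$, it stays nonnegative.

Every other point of $D$ is joined to the level $\sigma=\sigma_+(t_0)-C_2$ by a path of bounded length which stays far from $\partial D$. Cover this path by a bounded number of standard charts, in which $\Box$ is uniformly parabolic. The Harnack inequality \cite{Li} then gives $f\ge\delta>0$ on $D$ at time $t_0+1$. Thus $m_+(t_0+1)\le m_+(t_0)-\delta$.

The same argument, applied to $v_--m_-(t_0)$ on $\{\sigma\le\sigma_0\}$, gives $m_-(t_0+1)\ge m_-(t_0)+\delta$. \qed

\subsection{The limit metric}

\begin{teo}
Let $M=(\C^2\setminus0)/\langle{\rm diag}(\alpha_1,\alpha_2)\rangle$ be a Hopf surface with $\alpha_1\ne\alpha_2$, and let $g_t$ be any solution of the pluriclosed flow on $M$. There are automorphisms $\phi_t={\rm diag}(1,\lambda_t)$, with $\lambda_t>0$, such that $\phi_t^*g_t$ converges smoothly as $t\to\infty$ to a constant multiple of the metric $g_{a,b}$ in (\ref{sol}). This metric is a steady soliton.
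\end{teo}

\noindent{\bf Proof.} Pull back by ${\rm diag}(1,\lambda)$ preserves $\nabla^0$, $E_{11}$ and $E_{22}$. It transforms $\tau$ as a function and translates $\sigma_\pm$. Choose $\lambda_t$ so that the pulled back metric has $u(1,1)=0$ at time $t$. This is possible because $\tau$ tends to $\pm\infty$ at the two curves.

After the pull back, $\tau(1,1)=O(1)$ and $\sigma(1,1)=0$. Since $|\tau|$ grows at least linearly in $\sigma$ outside the neck, Lemma 5.2 gives $\sigma_\pm=O(1)$. By (\ref{v}) and Lemma 5.1, $G^{\pm1}$ is then bounded on compact subsets of $\C^2\setminus0$. The proof of Proposition 2.1 bounds all its derivatives.

Hence any sequence $t_i\to\infty$ has a subsequence along which $\phi_{t_i}^*G_{t_i+s}$, for $|s|\le1$, converges smoothly to a solution. We denote this solution again by $G$, and determine it in three steps.

\smallskip

{\em Step 1: $G$ is diagonal.} Let $\Upsilon=\nabla-\nabla^0$. Along the original flow the maxima of $|E_{11}|^2$, $|E_{22}|^2$ and $|\Upsilon|^2$ are nonincreasing, so in the limit they are independent of $s$. By the strong maximum principle these three functions are constant. Lemma 2.1 then gives
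\[
\nabla E_{11}=\nabla E_{22}=0,\qquad\nabla\Upsilon=0 .
\]

By (\ref{PQ}), $\langle E_{jk},E_{lm}\rangle=h_{lj}h'_{km}$ for positive hermitian matrices $h,h'$ of determinant one. Since $E_{11}$ and $E_{22}$ are parallel, the functions
\[
f_1=\langle E_{21},E_{11}\rangle=h_{12}h'_{11},\qquad f_2=\langle E_{12},E_{22}\rangle=h_{21}h'_{22}
\]
are holomorphic. Their product is real, hence constant. If it were nonzero, $f_1$ would extend to $\C^2$ without zeros. Evaluating $f_1\circ\gamma=(\alpha_1/\alpha_2)f_1$ at the origin would then give $\alpha_1=\alpha_2$. Therefore $h_{12}=0$, and in the same way $h'_{12}=0$.

So the $E_{jk}$ are orthogonal, and
\[
|E_{11}|^2=p,\quad|E_{22}|^2=p^{-1},\quad|E_{21}|^2=e^u,\quad|E_{12}|^2=e^{-u},
\]
with $p$ constant. In this frame $\Upsilon={\rm diag}(0,0,\partial u,-\partial u)$, and therefore $\nabla\partial u=0$.

\smallskip

{\em Step 2: the constant $p$.} Now let $\tau=\log|z_1/z_2|^2-u$ and $\mu=p/(p+e^\tau)$. Subscripts denote derivatives in $x_1,x_2$. The sections $F_1=(z_1/z_2)E_{12}$ and $F_2=(z_2/z_1)E_{21}$ have squared norms $e^\tau$ and $e^{-\tau}$. The map $\pi$ sends $E_{11},F_1$ to $\partial/\partial x_1$ and $E_{22},F_2$ to $\partial/\partial x_2$.

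The pair $E_{11},F_2$ is a holomorphic isotropic splitting, for which $E_{22}-F_2=\kappa\,dx_1$ and $F_1-E_{11}=-\kappa\,dx_2$. The shortest lifts of the two coordinate fields are
\[
(1-\mu)E_{11}+\mu F_1=E_{11}-\kappa\mu\,dx_2,\qquad
\mu E_{22}+(1-\mu)F_2=F_2+\kappa\mu\,dx_1 .
\]
Comparing with (\ref{G}), we find
\begin{equation}\label{lim}
g=p(1-\mu)|dx_1|^2+p^{-1}\mu\,|dx_2|^2,\qquad\beta=-\kappa\mu\,dx_1\wedge dx_2 .
\end{equation}

The relation $T_{12\bar1}=\partial_{\bar1}\beta_{12}$ reads $p\mu_2=-\kappa\mu_{\bar1}$, that is,
\begin{equation}\label{inv}
\tau_1+\kappa p\,\tau_{\bar2}=0 .
\end{equation}
So $\tau$ is invariant under translation of $(x_1,x_2)$ by the real plane $\Pi=\{(\zeta,\bar\kappa p\bar\zeta):\zeta\in\C\}$. Since $\tau\to\pm\infty$ as $\sigma\to\pm\infty$, the linear function $\sigma$ must vanish on $\Pi$. This forces $\kappa=1$ and $p=b/a$.

\smallskip

{\em Step 3: the function $\tau$.} As $\nabla\partial u=0$, the field $Y^j=g^{j\bar k}u_{\bar k}$ is holomorphic. It is invariant under $\Pi$, which spans $\C^2$ over $\C$. Hence it has constant components $c_1,c_2$, and
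\[
\tau_{\bar1}=1-c_1p(1-\mu),\qquad\tau_{\bar2}=-1-c_2\mu/p .
\]
Substitute in (\ref{inv}). Since $\mu$ takes all values in $(0,1)$, we get $c_1p=c_2=1-p$. It follows that
\[
d\tau=\big(b(1-\mu)+a\mu\big)\,d\sigma=\frac{ab(1+e^\tau)}{b+ae^\tau}\,d\sigma .
\]
With $\varrho=e^\tau/(1+e^\tau)$ this integrates to
\[
\sigma=\frac1a\log\varrho-\frac1b\log(1-\varrho)+{\rm const}.
\]
When the constant is zero, $\varrho=r^{-2a}|z_1|^2$, and (\ref{lim}) is $g_{a,b}$. The other values of the constant give the pull backs of $g_{a,b}$ by the maps ${\rm diag}(1,\lambda)$.

At $s=0$ the constant is fixed by $u(1,1)=0$. So the limit does not depend on the sequence $t_i$, and $\phi_t^*g_t$ converges. Multiplying $\lambda_t$ by a fixed number, we may arrange that the limit is $g_{a,b}$. Finally, for every $s$ the limit solution is a pull back of $g_{a,b}$, so $g_{a,b}$ is a steady soliton. \qed

\medskip

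\noindent{\bf Remark 3.} Applying Theorem 5.1 to a solution which moves by automorphisms shows that any steady soliton on $M$ is isometric to a multiple of $g_{a,b}$. In particular this holds for the solitons of \cite{St2,SU}.

\bigskip

\noindent{\bf Concluding remarks}

\smallskip
\noindent
For non-diagonal Hopf surfaces, Inoue surfaces and nilmanifolds we have proved long time existence, but we have not determined the asymptotic behaviour. On a non-diagonal Hopf surface one expects the complex structure to jump, in the limit, to that of the associated diagonal surface. Our method does not reach the surfaces of class VII with $b_2>0$. There $c_2(\cQ)\neq0$, so $\cQ$ has no flat connection. It would be of interest to know whether a flat connection with poles along the rational curves can play the same role on Kato surfaces.

\end{document}
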